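\documentclass[12pt]{amsart}
\usepackage[a4paper, left=28mm, right=28mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\OO{{\mathcal O}}
\def\arc{{\mathcal A}}
\def\ee{{\mathbf e}}
\numberwithin{equation}{section}
\begin{document}

\title[Totally real points on Fermat curves]{Fermat's Last Theorem over totally real fields of exponentially large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m$ be an odd prime power such that $\Q(\zeta_m)$ has odd class number, for instance any power of $3$. We prove Fermat's Last Theorem for the exponent $4m$ over every totally real field of degree less than $e^{cm}/m$, where $c>0$ is absolute. More precisely, the least degree of a non-trivial totally real point on $x^{2m}+y^4=1$ is bounded above and below by exponential functions of $m$. For an arbitrary exponent $n$, we prove that the Fermat curve has only finitely many totally real points of degree at most $n^2/19$.
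\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the Fermat curve $x^n+y^n=z^n$. A point on it is \textit{non-trivial} if no coordinate vanishes. We say that \textit{Fermat's Last Theorem holds for the exponent $n$ over a field $F$} if $F_n(F)$ contains no non-trivial point. For $n\geq3$ it holds over $\Q$, by Wiles \cite{Wiles}. On the other hand, a theorem of Moret-Bailly \cite{MB} shows that $F_n$ has infinitely many totally real points. This raises the following question.

\begin{ques}\label{Question}
How large must the degree of a totally real field be, if Fermat's Last Theorem for the exponent $n$ fails over it?
\end{ques}

The method of Frey curves works one field at a time, under arithmetic hypotheses on the field; see \cite{JM}, \cite{FS}. Results which are uniform in the field come from the study of low degree points on curves. In this way, Ishitsuka--Ito--Yoshikawa \cite{IIY} obtained the modularity of elliptic curves over totally real quintic fields with finitely many exceptions. Similarly, Debarre--Klassen \cite{DK} showed that $F_n$ has finitely many points of degree $\leq n-2$ when $n\geq7$.

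These two finiteness arguments apply to all points of the given degree, totally real or not. No such argument can reach the gonality, which is $n-1$ for $F_n$. Kraus \cite{Kraus} showed that the answer to Question \ref{Question} for $n=5$ is $6$. We know of no earlier bound which grows faster than $n$, even if finitely many exceptions are allowed.

In this paper we show that total reality is a very strong constraint. Our main theorem is the following.

\begin{thm}\label{Main}
There are effectively computable absolute constants $c_1,c_2>0$ with the following property. Let $m\geq5$ be an odd prime power such that the class number of $\Q(\zeta_m)$ is odd. Let $d(m)$ be the least degree of a totally real field containing non-zero $x,y$ with
\[ x^{2m}+y^4=1. \]
Then
\[ m^{-1}e^{c_1m}\ \leq\ d(m)\ \leq\ e^{c_2m}. \]
In particular, Fermat's Last Theorem for the exponent $4m$ holds over every totally real field of degree less than $m^{-1}e^{c_1m}$.
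\end{thm}

The hypothesis holds for every power of an odd prime $\ell\leq23$; see Remark \ref{Rem:class}. Note that the curve $x^{2m}+y^4=1$ has genus less than $3m$, and has infinitely many quartic points with a real conjugate. So Theorem \ref{Main} also shows that the degree in Moret-Bailly's theorem has no subexponential bound in terms of the degree of the curve, even for plane curves with coefficients $\pm1$ and a smooth rational point.

The proof uses the hyperelliptic curve $Y^2=1-X^m$. We show that its Jacobian has finite Mordell--Weil group. A totally real point then gives an analytic function whose values at $1/m,2/m,\ldots$ are cyclotomic integers, and we show that such a function has to be very large.

For general exponents, we have a finiteness theorem in a range comparable to the genus.

\begin{thm}\label{Main2}
Let $n\geq4$, and let $K\subset\R$ be a number field.
\begin{enumerate}
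\item The curve $F_n$ has only finitely many points of degree $\leq n^2/19$ over $K$ all of whose conjugates over $K$ are real.
\item For every $d$, all but finitely many points of degree $d$ over $K$ on $F_n$ have at most $56d^2/n^2$ real conjugates over $K$.
\end{enumerate}
\end{thm}

Thus, for each $n$, there is a finite list of totally real fields different from $\Q$ such that Fermat's Last Theorem for the exponent $n$ holds over every totally real field of degree $\leq n^2/19$ containing none of them. In particular, it holds over all but finitely many totally real fields of prime degree $\leq n^2/19$. The order of magnitude $n^2$ in Theorem \ref{Main2} (1) is optimal; see Remark \ref{Rem:sharp}.

The paper is organized as follows. Section \ref{S:strategy} reduces Theorem \ref{Main} to an arithmetic statement and an analytic statement. They are proved in Section \ref{S:MW} and Section \ref{S:AJ}, respectively. Section \ref{S:criterion} gives a finiteness criterion for points with many real conjugates on plane curves. We apply it to $F_n$ in Section \ref{S:Fermat}.

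\begin{rem}\label{Rem:class}
Ichimura--Nakajima \cite{IN} proved that, for every odd prime $\ell\leq509$ and every $\nu\geq1$, the class number of $\Q(\zeta_{\ell^\nu})$ is an odd multiple of that of $\Q(\zeta_\ell)$. The latter is $1$ for $\ell\leq19$, and $3$ for $\ell=23$. Hence Theorem \ref{Main} applies unconditionally to infinitely many exponents.
\end{rem}

\begin{rem}
We do not obtain an exponential bound for prime exponents $p$. Our method needs a finite Mordell--Weil group, whereas most factors of the Jacobian of $F_p$ have positive rank \cite{GR}. Also, Theorem \ref{Main2} depends on Faltings' theorem, and we cannot determine its exceptional points.
\end{rem}

\begin{rem}
Divisors supported on real points have been studied in real algebraic geometry, where one asks for a degree beyond which every divisor class has such a representative; see \cite{Scheiderer}, \cite{BKP}. Our problem concerns particular classes, namely those of finite order.
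\end{rem}

\section{Strategy of the proof}\label{S:strategy}

Let $m=2g+1\geq5$ be odd. Let $H_m$ be the projective smooth curve of genus $g$ over $\Q$ defined by
\[ Y^2=1-X^m, \]
and let $J_m$ be its Jacobian. We put $O=(0,1)$, and consider the open arc
\[ \arc=\{(X,Y)\in H_m(\R)\mid 0<X<1,\ Y>0\}. \]
The letter $C$ denotes an effectively computable absolute positive constant, which may change from line to line.

\begin{thm}\label{Thm:MW}
If $m$ is a prime power and $\Q(\zeta_m)$ has odd class number, then $J_m(\Q)$ is finite and is killed by $2m$.
\end{thm}

The second statement involves only the real curve.

\begin{thm}\label{Thm:AJ}
There is an effectively computable absolute constant $c_1>0$ such that the following hold for every odd $m\geq5$.
\begin{enumerate}
\item Let $d\geq1$, and let $P_1,\ldots,P_d\in\arc$ be points, not necessarily distinct. If $2m(P_1+\cdots+P_d-dO)$ is a principal divisor, then $md\geq e^{c_1m}$.
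\item For some $d$ with $1\leq d\leq C^m$, there are distinct points $P_1,\ldots,P_d\in\arc$ such that $P_1+\cdots+P_d-dO$ is principal.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $F$ be a totally real field of degree $d$, and let $x,y\in F^\times$ satisfy $x^{2m}+y^4=1$. For each embedding $\sigma\colon F\to\R$, the point $P_\sigma=(\sigma(x)^2,\sigma(y)^2)$ lies on $\arc$. The divisor $\sum_\sigma P_\sigma-dO$ is defined over $\Q$, so its class is killed by $2m$ by Theorem \ref{Thm:MW}. The lower bound follows from Theorem \ref{Thm:AJ} (1). A non-trivial point $(a:b:c)\in F_{4m}(F)$ gives the solution $x=(a/c)^2$, $y=(b/c)^m$. This proves the last assertion.

For the upper bound, take $P_1,\ldots,P_d$ as in Theorem \ref{Thm:AJ} (2). There is a function $f\in H^0(H_m,\OO(dO))\otimes_\Q\R$ with a simple zero at each $P_i$. Let $f'\in H^0(H_m,\OO(dO))$ be sufficiently close to $f$. Then $f'$ changes sign near each $P_i$, so it has $d$ distinct zeros on $\arc$. It has no other zero, since its degree is at most $d$. As $f'$ is defined over $\Q$, a zero $(X,Y)$ of $f'$ has degree $\leq d$, and all its conjugates lie on $\arc$. Then $(\sqrt X,\sqrt Y)$ is a totally real solution of $x^{2m}+y^4=1$ of degree $\leq4d$.
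\end{proof}

\section{The Mordell--Weil group}\label{S:MW}

In this section $m=\ell^\nu$ for an odd prime $\ell$. We write the curve as $y^2=x^m+1$, where $(x,y)=(-X,Y)$, and denote its point at infinity by $\infty$.

\subsection{The descent map}

We recall the $2$-descent on a hyperelliptic curve of odd degree; see \cite{Schaefer}. For a field $k$ of characteristic $0$, put $L_k=k[T]/(T^m-1)$. There is an injective homomorphism
\[ \delta\colon J_m(k)/2J_m(k)\to L_k^\times/L_k^{\times2}, \]
compatible with extensions of $k$, whose values have square norm. If $\mu_m\subset k$, then $L_k=\prod_{\zeta\in\mu_m}k$, and we write $\delta_\zeta$ for the components of $\delta$. For a closed point $P=(x,y)$ with residue field $M$, we abbreviate $\delta_\zeta(P-[M:k]\infty)$ to $\delta_\zeta(P)$. Modulo squares, we have
\begin{equation}\label{Eq:delta}
\delta_\zeta(P)=N_{M/k}(x+\zeta)\quad\text{if }x+\zeta\neq0,\qquad \prod_{\zeta\in\mu_m}\delta_\zeta(P)=1.
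\end{equation}

\begin{lem}\label{Lem:even}
Let $p\neq\ell$ be a prime, possibly $2$, and let $k=\Q_p^{\mathrm{ur}}$. Then every value of $\delta_\zeta$ has even valuation.
\end{lem}

\begin{proof}
Consider a closed point $P$ as above. The extension $M/k$ is totally ramified, so $v_k\circ N_{M/k}=v_M$. If $v_M(x)<0$, then $mv_M(x)=2v_M(y)$, and $v_M(x+\zeta)=v_M(x)$ is even. Otherwise $x+\zeta$ is a unit for all but at most one $\zeta$. The product formula in (\ref{Eq:delta}) takes care of the remaining one.
\end{proof}

\subsection{The local image at $2$}

Let $k=\Q_2^{\mathrm{ur}}$. An element $a\in k^\times$ of even valuation can be written as $a=b^2(1+2w)$ with $w\in\OO_k$. We put
\[ \lambda(a)=w\bmod 2\ \in\overline{\F}_2. \]
A square which is $1$ modulo $2$ is $1$ modulo $4$, and every element of $1+4\OO_k$ is a square. Hence $\lambda$ is a well-defined homomorphism with kernel $k^{\times2}$. We identify $\mu_m(k)$ with $\mu_m(\overline{\F}_2)$.

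\begin{lem}\label{Lem:local}
For each $\xi\in J_m(k)$, there is a Laurent polynomial
\[ w(T)=w_1T^{-1}+\cdots+w_gT^{-g},\qquad w_i\in\overline{\F}_2, \]
such that $\lambda(\delta_\zeta(\xi))=w(\zeta)$ for every $\zeta\in\mu_m$.
\end{lem}

\begin{proof}
By Riemann--Roch, $\xi$ is the class of $D-g\infty$ for an effective $k$-rational divisor $D$. So it suffices to treat $\delta_\zeta(P)$ for a closed point $P=(x,y)$ whose residue field $M$ has degree $e\leq g$ over $k$.

Assume $v_M(x)>0$. Then
\[ N_{M/k}(x+\zeta)=\zeta^e(1+a_1\zeta^{-1}+\cdots+a_e\zeta^{-e}), \]
where the $a_i\in2\OO_k$ are independent of $\zeta$. Since $\zeta$ is a square and $e\leq g$, the assertion follows.

Assume $v_M(x)\leq0$. We put $b=(y-1)x^{-g}$ and $\eta=\zeta^{-g}$, so that $\eta^2=\zeta$. From $(y-1)(y+1)=x^{2g+1}$ we obtain $v_M(b)=v_M(x)/2$ and $x=b^2+2bx^{-g}$. Therefore
\[ x+\zeta=(b+\eta)^2+2b(x^{-g}-\eta). \]
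If $v_M(x+\zeta)\leq0$, it follows that
\[ x+\zeta=(b+\eta)^2(1+2u),\qquad u=\frac{b(x^{-g}-\zeta^{-g})}{(b+\eta)^2}\in\OO_M. \]
As $N_{M/k}(1+2u)\equiv1+2\,\mathrm{Tr}_{M/k}(u)\pmod4$, we get $\lambda(\delta_\zeta(P))=e\bar u$. Here the bar denotes the image in the residue field $\overline{\F}_2$ of $M$.

If $v_M(x)<0$, then $\bar u=0$ for all $\zeta$, and we take $w=0$. If $v_M(x)=0$ and $\zeta\neq\bar x$, then
\[ e\bar u=e\bar b\,\frac{\bar x^{-g}+\zeta^{-g}}{\bar x+\zeta}=w(\zeta),\qquad\text{where}\quad w(T)=e\bar b\sum_{i=1}^g\bar x^{\,i-g-1}T^{-i}. \]
Both $\lambda(\delta_\zeta(P))$ and $w(\zeta)$ have sum $0$ over $\mu_m$. So the equality $\lambda(\delta_\zeta(P))=w(\zeta)$ also holds for $\zeta=\bar x$, if $\bar x\in\mu_m$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:MW}}

We have $L_\Q=\prod_{j=0}^\nu L_j$ with $L_j=\Q(\zeta_{\ell^j})$. Each $L_j$ has odd class number, because $L_\nu/L_j$ is totally ramified at $\ell$. Let $v_j$ be the valuation of $L_j$ at the unique prime above $\ell$. For $\alpha=(\alpha_j)\in\delta(J_m(\Q))$, the norm condition says that $\sum_jv_j(\alpha_j)$ is even.

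For $1\leq j\leq\nu$, let $T_j\in J_m(\Q)[2]$ be the class of $\sum_\zeta((-\zeta,0)-\infty)$, where $\zeta$ runs over the roots of unity of order $\ell^j$. For $i\neq j$, the $i$-th component of $\delta(T_j)$ is $\Phi_{\ell^j}(\zeta_{\ell^i})$. Its valuation is $\varphi(\ell^{\min(i,j)})$, which is odd only for $i=0$. Hence $\delta(T_j)$ has odd valuation exactly at $v_0$ and $v_j$.

We claim that the $\delta(T_j)$ generate $\delta(J_m(\Q))$. Let $\alpha\in\delta(J_m(\Q))$. After multiplying by some of the $\delta(T_j)$, we may assume that every $v_j(\alpha_j)$ is even. By Lemma \ref{Lem:even}, all valuations of $\alpha_j$ are then even. Since the class number is odd, we may assume that $\alpha_j$ is a unit.

A unit of $L_j$ is the product of a root of unity and a real unit \cite[Corollary 4.13]{Washington}. So the class of $\alpha$ modulo squares is invariant under $T\mapsto T^{-1}$. The Laurent polynomial $w$ given by Lemma \ref{Lem:local} therefore satisfies $w(\zeta)=w(\zeta^{-1})$ for all $\zeta\in\mu_m$. The polynomial $T^g(w(T)-w(T^{-1}))$ has degree less than $m$ and has $m$ roots, so it vanishes. As $w$ involves only negative powers of $T$, we get $w=0$.

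This means that $L_j(\sqrt{\alpha_j})/L_j$ is unramified above $2$. It is unramified at the other finite places, since $\alpha_j$ is a unit. The field $L_j$ is either $\Q$, or totally imaginary of odd class number. Hence $\alpha_j$ is a square, and the claim is proved. Thus $J_m(\Q)/2J_m(\Q)$ is generated by torsion points, and $J_m(\Q)$ is finite.

Finally, let $q\equiv-1\pmod{2m}$ be a prime. Over $\F_q$, the curve $H_m$ is covered by the Hermitian curve $x^{q+1}+y^{q+1}=1$. The Frobenius of $\F_{q^2}$ acts as $-q$ on the Jacobian of the Hermitian curve, hence on $J_m$. So $q+1$ kills $J_m(\F_{q^2})$. The finite group $J_m(\Q)$ injects into $J_m(\F_q)$, since $q$ is an odd prime of good reduction. By Dirichlet's theorem, the greatest common divisor of these numbers $q+1$ is $2m$. This proves Theorem \ref{Thm:MW}.
\qed

\section{The Abel--Jacobi map on a real arc}\label{S:AJ}

\subsection{Periods}

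We write $\ee(s)=\exp(2\pi\sqrt{-1}\,s)$ and $\zeta=\ee(1/m)$. The forms $\omega_a=X^{a-1}dX/Y$ for $1\leq a\leq g$ are a basis of the holomorphic differentials on $H_m$. Put
\[ \Omega_a=\int_0^1\frac{X^{a-1}\,dX}{\sqrt{1-X^m}},\qquad 0<\Omega_a\leq\frac\pi2. \]
Let $\Lambda\subset\C^g$ be the period lattice for this basis.

\begin{lem}\label{Lem:periods}
\begin{enumerate}
\item Every element of $\Lambda$ is of the form $(\Omega_a\,u(\zeta^a))_{1\leq a\leq g}$ for some $u\in\Z[z]$.
\item Every point of $\R^g$ is within distance $Cm^2$ of $\Lambda\cap\R^g$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $X^m\colon H_m\to\PP^1$ is branched only over $0,1,\infty$. So the preimage of $[0,1]$ is a graph whose complement is a union of discs, and the cycles of this graph generate $H_1(H_m(\C),\Z)$. Its edges are the images of $\arc$ under $(X,Y)\mapsto(\zeta^jX,\pm Y)$. The integral of $\omega_a$ over such an edge is $\pm\zeta^{aj}\Omega_a$. This proves (1).

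Let $\gamma_j$ be the path in the graph from $(0,1)$ to $(0,-1)$ through $(\zeta^j,0)$. The cycle $\gamma_j+\gamma_{-j}-2\gamma_0$ has the real period vector $(2\Omega_a(\zeta^{aj}+\zeta^{-aj}-2))_a$, of length at most $4\pi\sqrt g$. These vectors span $\R^g$, by the linear independence of the characters of $\Z/m\Z$. This proves (2).
\end{proof}

For $0<t<1$ and $\mathrm{Re}\,s>0$, we put
\[ \beta(s)=\int_0^1\frac{\tau^{s-1}\,d\tau}{\sqrt{1-\tau}}=\frac{\sqrt\pi\,\Gamma(s)}{\Gamma(s+1/2)},\qquad I_t(s)=\frac1{\beta(s)}\int_0^t\frac{\tau^{s-1}\,d\tau}{\sqrt{1-\tau}}. \]
The function $I_t$ is holomorphic. For $P=(X,Y)\in\arc$ and $t=X^m$, integration along $\arc$ gives
\begin{equation}\label{Eq:AJ}
\int_O^P\omega_a=\Omega_a\,I_t(a/m).
\end{equation}

\begin{lem}\label{Lem:beta}
\begin{enumerate}
\item We have $|I_t(s)|\leq C$ on the disc $|s-1|\leq7/8$, and on the solid triangle with vertices $0$, $(1+\sqrt{-1})/4$, $1/2$, with the vertex $0$ removed.
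\item For real $s>0$, the function $I_t(s)$ takes values in $(0,1)$ and is strictly decreasing in $s$.
\item Put $\chi(t)=0$ if $t\leq1/2$, and $\chi(t)=1$ otherwise. For $1/4\leq s\leq5/4$, we have
\[ |I_t(s)-\chi(t)|\leq C\,\bigl(I_t(1/4)-I_t(3/4)\bigr). \]
\end{enumerate}
\end{lem}

\begin{proof}
We have $|I_t(s)|\leq\beta(\mathrm{Re}\,s)/|\beta(s)|$. The function $s\beta(s)$ is holomorphic and non-zero for $\mathrm{Re}\,s>-1/2$, and $|s|/\mathrm{Re}\,s$ is bounded on both regions. This gives (1).

For (2), write
\[ \frac{I_t(s)}{1-I_t(s)}=\int_0^t\frac{(\tau/t)^s\,d\tau}{\tau\sqrt{1-\tau}}\ \bigg/\int_t^1\frac{(\tau/t)^s\,d\tau}{\tau\sqrt{1-\tau}}. \]
The numerator is strictly decreasing in $s$, and the denominator is increasing.

For (3), put $\psi(t)=I_t(1/4)-I_t(3/4)$. It is continuous and positive on $(0,1)$. By (2), it is enough to bound $I_t(1/4)/\psi(t)$ as $t\to0$, and $(1-I_t(5/4))/\psi(t)$ as $t\to1$. Both bounds follow from
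\[ I_t(s)\sim\frac{t^s}{s\beta(s)}\quad(t\to0),\qquad 1-I_t(s)\sim\frac{2\sqrt{1-t}}{\beta(s)}\quad(t\to1), \]
together with $\beta(3/4)<\beta(1/4)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:AJ} (1)}

Write $P_i=(X_i,Y_i)$ and $t_i=X_i^m$. We put
\[ M=md,\qquad S(s)=2m\sum_{i=1}^dI_{t_i}(s). \]
By Abel's theorem, (\ref{Eq:AJ}) and Lemma \ref{Lem:periods} (1), there is $u\in\Z[z]$ with $S(a/m)=u(\zeta^a)$ for $1\leq a\leq g$. Since these values are real,
\begin{equation}\label{Eq:values}
S(a/m)=u(\zeta^a)=u(\zeta^{-a})\qquad(1\leq a\leq g).
\end{equation}
We shall see that, unless $M$ is exponentially large, this forces $S$ to be very close to an even periodic function. But $S$ is decreasing. The first step is in the spirit of P\'olya's use of finite differences for integer-valued entire functions \cite{Polya}.

\medskip\noindent
\textit{Step 1. A Laurent polynomial of small degree.}
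Let $r$ be the least integer with $4^r>M$, and put
\[ \Delta(z)=(z-z^{-1})^{2r}. \]
Let $h$ be the continuous even function of period $1$ on $\R$ such that $h(0)=0$ and $h(s)=S(s)\Delta(\ee(s))$ for $0<s\leq1/2$. For $k\geq1$, its Fourier coefficients are
\[ \hat h(\pm k)=2\,\mathrm{Re}\int_0^{1/2}S(s)\Delta(\ee(s))\,\ee(ks)\,ds. \]
We move the path to the two upper sides of the triangle in Lemma \ref{Lem:beta} (1). There we have $|S(s)|\leq CM$ and $|\ee(s)-\ee(-s)|\leq C\,\mathrm{Im}\,s$. Hence
\[ |\hat h(\pm k)|\leq CM\int_0^\infty(Cy)^{2r}e^{-2\pi ky}\,dy\leq M\,\frac{(Ar)^{2r}}{k^{2r+1}} \]
for an absolute integer $A\geq1$. In particular, the Fourier series of $h$ converges absolutely. With $R=2Ar$, we obtain
\begin{equation}\label{Eq:tail}
\sum_{|k|>R}|\hat h(k)|\leq2M(Ar)^{2r}\int_R^\infty\frac{dk}{k^{2r+1}}\leq4^{-r}M<1.
\end{equation}

Let $B(z)=\sum_{|j|\leq g}b_jz^j$ be the Laurent polynomial with integer coefficients which is congruent to $u(z)\Delta(z)$ modulo $z^m-1$. By (\ref{Eq:values}) and $\Delta(1)=0$, we have $B(\zeta^a)=h(a/m)$ for every integer $a$. Therefore
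\[ b_j=\frac1m\sum_{a\bmod m}h(a/m)\zeta^{-aj}=\sum_{k\equiv j\ (\mathrm{mod}\ m)}\hat h(k). \]
The first expression shows that $b_j=b_{-j}$ and $|b_j|\leq2M\cdot4^r\leq8M^2$. In the second one, every $k$ satisfies $|k|\geq|j|$. Since $b_j$ is an integer, (\ref{Eq:tail}) gives
\[ b_j=0\qquad\text{for }|j|>R. \]

\medskip\noindent
\textit{Step 2. Analytic continuation.}
Consider the holomorphic function
\[ E(s)=S(s)\Delta(\ee(s))-B(\ee(s))\qquad(\mathrm{Re}\,s>0). \]
We have $M\geq5$ and $r,R\leq C\log M$. So Step 1 and Lemma \ref{Lem:beta} (1) give $|E(s)|\leq M^C$ on the disc $|s-1|\leq7/8$.

The function $E$ vanishes at $a/m$ for $1\leq a\leq g$. At least $m/8$ of these zeros lie in the smaller disc $|s-1|\leq3/4$. The Blaschke factor of the larger disc attached to such a zero has absolute value at most $84/85$ on the smaller disc. By the maximum principle,
\begin{equation}\label{Eq:small}
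|E(s)|\leq\varepsilon\quad(1/4\leq s\leq5/4),\qquad\text{where}\quad\varepsilon=M^C(84/85)^{m/8}.
\end{equation}

\medskip\noindent
\textit{Step 3. Monotonicity.}
Since $B(z)=B(z^{-1})$, the function $B(\ee(s))$ takes the same value at $s=1/4$ and $s=3/4$. At both points $\Delta(\ee(s))=(-4)^r$. So (\ref{Eq:small}) gives
\[ S(1/4)-S(3/4)\leq2\cdot4^{-r}\varepsilon. \]
Put $N=2m\sum_i\chi(t_i)\in\Z$. Summing Lemma \ref{Lem:beta} (3) over $i$, we get $|S(s)-N|\leq C4^{-r}\varepsilon$ for $1/4\leq s\leq5/4$. As $s$ runs over this interval, $\ee(s)$ runs over the unit circle, on which $|\Delta|\leq4^r$. Using (\ref{Eq:small}) again, we find
\[ |B(z)-N\Delta(z)|\leq C\varepsilon\qquad(|z|=1). \]

Suppose that the right-hand side is less than $1$. The coefficients of $B-N\Delta$ are then integers of absolute value less than $1$, so $B=N\Delta$. Since $E(a/m)=0$ and $\Delta(\zeta^a)\neq0$ for $a=1,2$, we get $S(1/m)=S(2/m)=N$. This contradicts Lemma \ref{Lem:beta} (2).

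Hence $C\varepsilon\geq1$. As $M\geq5$, this gives $M^C\geq(85/84)^{m/8}$, which proves Theorem \ref{Thm:AJ} (1).
\qed

\subsection{Proof of Theorem \ref{Thm:AJ} (2)}

Put $\xi_i=i/(2g)$ for $1\leq i\leq g$. Let $Q\subset\R^g$ be the cube defined by $|X_i-\xi_i|<1/(4g)$. The coordinates of a point of $Q$ are distinct and lie in $(0,3/4)$. Define $\Theta\colon Q\to\R^g$ by
\[ \Theta(X_1,\ldots,X_g)=\bigg(\sum_{i=1}^g\int_0^{X_i}\frac{X^{a-1}\,dX}{\sqrt{1-X^m}}\bigg)_{1\leq a\leq g}. \]
Its second derivatives are bounded by $C$. The entries of the inverse of its Jacobian matrix at $(\xi_i)$ are the coefficients of the polynomials
\[ \sqrt{1-\xi_i^m}\ \prod_{j\neq i}\frac{X-\xi_j}{\xi_i-\xi_j}. \]
They are bounded by $(3g)^{g-1}/((i-1)!\,(g-i)!)\leq C^m$. By the inverse function theorem with these bounds, $\Theta$ maps an open subset of $Q$ homeomorphically onto an open ball $U$ of radius at least $C^{-m}$.

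By Lemma \ref{Lem:periods} (2), there is an integer $k$ with $3\leq k\leq C^m$ such that the dilated ball $kU$ contains a period $v\in\Lambda$. The tuples $(v_1,\ldots,v_k)\in U^k$ with sum $v$ form a non-empty open subset of an affine space. Since $k\geq3$, its projection to any two factors is an open map. So, outside a nowhere dense set of tuples, the $kg$ coordinates of $\Theta^{-1}(v_1),\ldots,\Theta^{-1}(v_k)$ are distinct.

These coordinates determine $d=kg$ distinct points $P_i\in\arc$. The divisor $\sum_iP_i-dO$ is principal by Abel's theorem.
\qed

\medskip
This finishes the proof of Theorem \ref{Main}.

\section{A finiteness criterion for points with many real conjugates}\label{S:criterion}

\subsection{Statement}

Let $K\subset\R$ be a number field, and let $V\subset\PP^2$ be a smooth plane curve of degree $n\geq4$ over $K$. Degrees and conjugates of points are taken over $K$. For an algebraic point $P$, let $D_P\subset V(\C)$ be the set of its conjugates, which we also regard as a divisor. Let $r(P)$ be the number of real points in $D_P$.

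\begin{thm}\label{Thm:criterion}
Let $A\geq1$, and let $V^\circ\subset V$ be a non-empty open subscheme. Assume that every complex plane curve of degree $k<n/2$ contains at most $Ak^2$ points of $V^\circ(\R)$. Let $d\geq1$.
\begin{enumerate}
\item If $d<An^2/(2(A+1)^2)$, only finitely many points $P$ of degree $d$ satisfy $r(P)=d$.
\item Only finitely many points $P$ of degree $d$ satisfy $r(P)>8Ad^2/n^2$.
\end{enumerate}
\end{thm}

We use two known tools. The first is the argument of Abramovich--Harris \cite{AH} and Frey \cite{Frey}, arranged so that it yields a reduced divisor made of the given points.

\begin{lem}\label{Lem:Faltings}
Every infinite set of points of degree $d$ on $V$ contains non-conjugate points $P,Q$ with $h^0(D_P+D_Q)\geq2$.
\end{lem}

\begin{proof}
Let $W_d\subset\mathrm{Pic}^d_{V/K}$ be the variety of effective classes. By Faltings \cite{Faltings}, $W_d(K)$ is contained in finitely many translates of abelian varieties lying in $W_d$. Choose non-conjugate $P,Q$ whose classes lie in the same one, a translate of $B$, say.

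If $B=0$, then $D_P\sim D_Q$, and already $h^0(D_P)\geq2$. Otherwise, the classes $[D_P]+b$ and $[D_Q]-b$ are effective for each of the infinitely many $b\in B(\C)$. If $h^0(D_P+D_Q)=1$, all these classes would be represented by subdivisors of $D_P+D_Q$. This is impossible.
\end{proof}

The second is the vector bundle method of Reider and Lazarsfeld \cite{Lazarsfeld}. It was applied to low degree points by Smith--Vogt \cite{SV}.

\begin{lem}\label{Lem:Reider}
Let $D$ be a reduced effective divisor on $V_\C$ with $h^0(D)\geq2$ and $\deg D<n^2/4$. Then there are an integer $k$ with $1\leq k<n/2$ and a subset $Z\subset D$ with $|Z|\geq k(n-k)$ which lies on a plane curve of degree $k$.
\end{lem}

\begin{proof}
By Riemann--Roch, $D$ imposes dependent conditions on the canonical system, which is cut out by the forms of degree $n-3$. Let $Z\subset D$ be a minimal dependent subset. Every form of degree $n-3$ vanishing at all but one point of $Z$ vanishes on $Z$. By the Serre construction \cite[Theorem 5.1.1]{HL}, there is an exact sequence
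\[ 0\to\OO_{\PP^2}\to\mathcal E\to\mathcal I_Z(n)\to0 \]
with $\mathcal E$ locally free.

We have $c_1(\mathcal E)^2=n^2>4|Z|=4c_2(\mathcal E)$. So $\mathcal E$ is unstable by Bogomolov's inequality \cite[Theorem 3.4.1]{HL}. Thus it has a saturated subsheaf $\OO(n-k)$ with $k<n/2$. The quotient is $\mathcal I_W(k)$ for a finite subscheme $W$, and comparing $c_2$ gives $|Z|\geq k(n-k)$. The composite $\OO(n-k)\to\mathcal I_Z(n)$ is non-zero, since $n-k>0$. Hence a non-zero form of degree $k$ vanishes on $Z$, and $k\geq1$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:criterion}}

We may assume $8d<n^2$. Indeed, this follows from the hypothesis of (1), and (2) is trivial otherwise.

Suppose that one of the two sets is infinite. We discard the finitely many points outside $V^\circ$, and take $P,Q$ as in Lemma \ref{Lem:Faltings}. Applying Lemma \ref{Lem:Reider} to $D_P+D_Q$, we get $k$ and $Z$ with
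\[ k(n-k)\leq|Z|\leq2d. \]

Let $G$ be the Galois group over $K$ of the field generated by the points of $D_P+D_Q$. Lying on a curve of degree $k$ is a rank condition on the coordinates, so $\sigma Z$ lies on such a curve for each $\sigma\in G$. Therefore $\sigma Z$ has at most $Ak^2$ real points.

On the other hand, $G$ is transitive on $D_P$ and on $D_Q$. So the average number of real points of $\sigma Z$ is at least $\rho|Z|$, where $\rho=\min\{r(P),r(Q)\}/d$. Hence
\[ \rho|Z|\leq Ak^2. \]

In case (1), we have $\rho=1$, so $n-k\leq Ak$. Thus $n/(A+1)\leq k<n/2$, and
\[ 2d\geq k(n-k)\geq An^2/(A+1)^2, \]
a contradiction. In case (2), we use $k<2|Z|/n$ to get $\rho<4A|Z|/n^2\leq8Ad/n^2$, again a contradiction.
\qed

\section{Application to Fermat curves}\label{S:Fermat}

\subsection{Real intersections with curves of small degree}

A curve of degree $k$ meets $F_n$ in $kn$ complex points. That the number of real ones is bounded independently of $n$ is an instance of Khovanskii's theory of fewnomials \cite{Khovanskii}; Koiran--Portier--Tavenas \cite{KPT} give the bound $O(k^3)$. We need a quadratic bound, and obtain it by Rolle's theorem, as in those works.

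\begin{lem}\label{Lem:Rolle}
A complex plane curve $\Gamma$ of degree $k<n$ contains at most $7k^2$ non-trivial real points of $F_n$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is integral and is not a coordinate line. If $\Gamma$ differs from its complex conjugate, it has at most $k^2$ real points by B\'ezout's theorem. So we assume that $\Gamma$ is defined over $\R$, and use affine coordinates $x,y$ with $z=1$.

If $x$ or $y$ is constant on $\Gamma$, there are at most $2$ points to count. The function $f=x^n+y^n-1$ is not zero on $\Gamma$, since $F_n$ is irreducible of degree $n>k$. If $f$ is constant, there is nothing to count. So we assume that $x,y,f$ are non-constant.

Let $\widetilde\Gamma$ be the normalization, $\gamma$ its genus, and $\kappa$ the number of singular points of $\Gamma$. Then $\gamma+\kappa\leq(k-1)(k-2)/2$. Let $\Sigma\subset\widetilde\Gamma(\C)$ consist of the points above the three coordinate lines and the zeros of $dx/x$ and $dy/y$. Each of these differentials has at most $2k$ poles, all simple. Hence
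\[ 2\leq|\Sigma|\leq3k+2(2\gamma-2+2k)=4\gamma-4+7k. \]

For a non-zero real function or differential $\phi$ on $\widetilde\Gamma$, let $N(\phi)$ be the number of its zeros on $\widetilde\Gamma(\R)\setminus\Sigma$. This set is a union of circles and at most $|\Sigma|$ open intervals. So Rolle's theorem gives $N(\phi)\leq N(d\phi)+|\Sigma|$ for every non-constant function $\phi$ which is regular outside $\Sigma$. We have
\[ df=nx^{n-1}(1+u)\,dx,\qquad u=\frac{y^{n-1}\,dy}{x^{n-1}\,dx}, \]
and $u$ has no zeros or poles outside $\Sigma$. Thus $N(f)\leq N(1+u)+|\Sigma|$.

If $u$ is constant, then $N(1+u)=0$ because $df\neq0$. Otherwise $du/u$ has only simple poles, contained in $\Sigma$, so it has at most $2\gamma-2+|\Sigma|$ zeros. In both cases $N(1+u)\leq2\gamma-2+2|\Sigma|$.

Every smooth real point of $\Gamma$ lifts to $\widetilde\Gamma(\R)$, but it may lie in $\Sigma$. To include such points, we refine the first application of Rolle's theorem. Let $N^*(f)$ be the number of zeros of $f$ on the whole of $\widetilde\Gamma(\R)$. They cut the circles containing them into $N^*(f)$ open arcs. Each arc contains a point of $\Sigma$, or a zero of $df$ outside $\Sigma$. So $N^*(f)\leq N(1+u)+|\Sigma|$ as well. The number of points to be counted is therefore at most
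\[ \kappa+N^*(f)\leq\kappa+2\gamma-2+3|\Sigma|\leq14(\gamma+\kappa)-14+21k\leq7k^2.\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{Main2}}

By Lemma \ref{Lem:Rolle}, Theorem \ref{Thm:criterion} applies to $V=F_n$ with $A=7$, where $V^\circ$ is the locus of non-trivial points. Since $7/128>1/19$ and $8A=56$, both assertions follow.
\qed

\begin{rem}\label{Rem:sharp}
Theorem \ref{Main2} (1) becomes false if $n^2/19$ is replaced by $n^2/2$. Let $g_n=(n-1)(n-2)/2$. By \cite{MB}, there is a totally real field $K$ such that $F_n(K)$ contains $g_n+1$ distinct points. By Riemann--Roch, some non-constant $f\in K(F_n)$ has at most simple poles at these points and no other poles. Under each real embedding of $K$, all poles of $f$ are real and simple. So the fibres of $f$ over large integers consist of totally real points, of degree at most $g_n+1\leq n^2/2$ over $K$. In particular, the exponential bound of Theorem \ref{Main} does not persist over every totally real base field.
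\end{rem}

\end{document}
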